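\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
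\newcommand{\cV}{\mathcal V}
\newcommand{\bD}{\mathbf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sa}{\mathrm{sa}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Strong $1$-boundedness and $L^2$-derivations]{Integrating $L^2$-derivations: strong $1$-boundedness for graph products and finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the strongly $1$-bounded graph products of arbitrary Connes embeddable tracial von Neumann algebras. For finite dimensional vertex algebras, with any traces, the condition is that the first $L^2$-Betti number vanishes, and the microstates free entropy dimension equals $1-\beta^0_{(2)}+\beta^1_{(2)}$. We prove the same formula for every finitely presented hyperlinear group, and we show that every finitely presented group with positive first $L^2$-Betti number is Cartan-rigid. The main idea is that finite presentation forces a dense set of $L^2$-derivations to decay fast enough to be integrated to deformations inside a free product.
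\end{abstract}

\maketitle

\section{Introduction}

The $1$-bounded entropy $h(M)$ of Hayes \cite{Hayes} measures how many matrix approximations a tracial von Neumann algebra has up to unitary conjugation. It is finite exactly when $M$ is strongly $1$-bounded, a notion due to Jung \cite{JungS1B}. The first $L^2$-Betti number of a dense $*$-subalgebra counts infinitesimal deformations of these approximations, so the two invariants ought to be related. To pass from a vanishing Betti number to finite entropy, one needs a determinant bound. To pass from a positive Betti number to infinite entropy, one needs to integrate derivations that are only known to be square summable.

Charlesworth, de Santiago, Hayes, Jekel, Kunnawalkam Elayavalli and Nelson \cite{CdSHJKN} studied this question for the graph product $M$ of tracial von Neumann algebras $M_v$ over a finite graph $\cG=(\cV,\cE)$ with at least two vertices. Let $A$ be the $*$-algebra generated by the $M_v$. They proved that $M$ is strongly $1$-bounded if the $M_v$ are finite dimensional, their central projections have rational traces, and $\beta^1_{(2)}(A,\tau)=0$. They also showed that for diffuse Connes embeddable $M_v$, strong $1$-boundedness is equivalent to connectedness of $\cG$.

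We give a criterion that covers all vertex algebras. Let $\beta_\cG$ be the $M\ovt M^{\op}$-dimension of the space of derivations $A\to L^2(M)\otimes L^2(M)$ that are inner on each $M_v$, modulo the closure of the inner derivations. This is the dimension of the kernel of the explicit matrix \eqref{eq:D}, and it depends only on $\cG$ and the atomic parts of the $M_v$. Let $M_{\mathrm{lk}(v)}$ be the von Neumann algebra generated by the $M_w$ with $w$ adjacent to $v$.

\begin{introthm}[Section \ref{sec:proofAB}]\label{thm:A}
Let $M$ be the graph product of Connes embeddable tracial von Neumann algebras $(M_v,\tau_v)$ over a finite graph $\cG$. Then $M$ is strongly $1$-bounded if and only if both of the following hold:
\begin{enumerate}[(1)]
\item $\beta_\cG=0$;
\item for every vertex $v$, either $M_v$ is strongly $1$-bounded or $M_{\mathrm{lk}(v)}$ is diffuse.
\end{enumerate}
\end{introthm}

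If some $M_v$ is not Connes embeddable then $h(M)=-\infty$, so no case is left out. Diffuseness of $M_{\mathrm{lk}(v)}$ can be decided using the description of atoms by Charlesworth and Jekel \cite{CJ}. For diffuse vertex algebras, $\beta_\cG+1$ is the number of components of $\cG$, and we recover the connectedness criterion. For finite dimensional vertex algebras we remove the rationality assumption, prove the converse, and compute Voiculescu's microstates free entropy dimension $\delta_0$.

\begin{introthm}[Section \ref{sec:proofAB}]\label{thm:B}
Suppose that each $M_v$ is finite dimensional, with an arbitrary faithful tracial state. Then $M$ is strongly $1$-bounded if and only if $\beta^1_{(2)}(A,\tau)=0$. Moreover, every finite self-adjoint tuple $x$ generating the algebra $A$ satisfies
\[
\delta_0(x)=1-\beta^0_{(2)}(A,\tau)+\beta^1_{(2)}(A,\tau).
\]
\end{introthm}

It is conjectured in \cite{CdSHJKN} that the equivalence in Theorem \ref{thm:B} holds whenever $A$ is a finitely presented, algebraically sofic, weak$^*$-dense $*$-subalgebra of $M$. In that generality the conjecture fails for a simple reason (Proposition \ref{prop:counter}). However, two cases are singled out there, namely the graph products above and sofic groups, and it holds in both.

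\begin{introthm}[Section \ref{sec:proofCD}]\label{thm:C}
Let $\Gamma$ be a finitely presented group with $L(\Gamma)$ Connes embeddable. Every finite self-adjoint tuple $x$ generating the algebra $\bC\Gamma$ satisfies
\[
\delta_0(x)=1-\beta^0_{(2)}(\Gamma)+\beta^1_{(2)}(\Gamma).
\]
If $\beta^1_{(2)}(\Gamma)>0$, then $L(\Gamma)$ is not strongly $1$-bounded. If $\Gamma$ is sofic, then $L(\Gamma)$ is strongly $1$-bounded if and only if $\beta^1_{(2)}(\Gamma)=0$.
\end{introthm}

The deformations behind Theorem \ref{thm:C} exist without any approximation hypothesis. Popa and Vaes proved uniqueness of Cartan subalgebras for actions of weakly amenable groups with positive first $L^2$-Betti number \cite{PV}, and it has been conjectured that weak amenability is unnecessary. Using the normalizer theorem of Ioana and Vaes \cite{Ioana,Vaes}, we confirm this for finitely presented groups.

\begin{introthm}[Section \ref{sec:proofCD}]\label{thm:D}
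Let $\Gamma$ be finitely presented with $\beta^1_{(2)}(\Gamma)>0$. Then $L(\Gamma)$ has no Cartan subalgebra. For every free ergodic probability measure preserving action $\Gamma\curvearrowright X$, the algebra $L^\infty(X)$ is the only Cartan subalgebra of $L^\infty(X)\rtimes\Gamma$ up to unitary conjugacy.
\end{introthm}

The upper bounds on $\delta_0$ in Theorems \ref{thm:B} and \ref{thm:C} are due to Connes and Shlyakhtenko \cite{CS}, using \cite{BCG}. Strong $1$-boundedness for finitely presented sofic groups with $\beta^1_{(2)}=0$ is due to Shlyakhtenko \cite{ShlSofic}, following Jung \cite{JungRank}; see also \cite{HJKvan}. The non-microstates analogue of the formula in Theorem \ref{thm:C} is in \cite{MS}. For $\delta_0$ the formula was known for classes of groups built by amalgamating over amenable subgroups \cite{BDJ,ShlLower}.

The strategy of bounding $\delta_0$ from below by integrating derivations is Shlyakhtenko's \cite{ShlLower}. He proposed both the flow and the stochastic equation used here, and carried out the strategy for polynomial or sufficiently analytic coefficients. Dabrowski \cite{Dab} treated Lipschitz conjugate variables, and reduced the case of a group cocycle to conservativity of a Markov process. Gamm and Thom \cite{GT} recently integrated cocycles to Hilbert--Schmidt deformations of the regular representation, which is a different kind of deformation.

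Our main new point is that the necessary regularity is automatic on a dense set. Derivations form the kernel of a finite matrix. At a small cost in von Neumann dimension, one can require a kernel vector to vanish near the boundaries of a random partition. It then splits into kernel vectors supported on single cells, and averaging these produces decay. For groups we do this for each conditionally negative definite function and combine the results by the minimax theorem (Proposition \ref{prop:lipschitz}). For graph products we use a noncommutative version (Lemma \ref{lem:decay}). Random partitions of this kind are familiar from invariant percolation; see Mukherjee and Recke \cite{MR}. Rationality is removed by a separate observation: a large denominator costs little if it occurs only in a summand of small rank.

We do not obtain a combinatorial formula for $\beta_\cG$, and our proofs of Theorems \ref{thm:C} and \ref{thm:D} use finite presentation in an essential way. The formulas for $\delta_0$ concern generators of a fixed $*$-algebra, so they are consistent with the announced isomorphism of the free group factors \cite{OAI}.

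\tableofcontents

\section{Preliminaries}

Traces are faithful normal tracial states, and $L^p$-norms of matrices use the normalized trace $\tr$. For tuples, $\|x\|_2^2=\sum_i\|x_i\|_2^2$. If $D$ is a rectangular matrix over a tracial von Neumann algebra, or over its $L^2$-space, then $\mu_D$ is the spectral measure of $|D|$ with respect to $\Tr\otimes\tau$, and $\rk D=\mu_D((0,\infty))$. Algebraic tensor products are written $\odot$.

\subsection{Graph products}

We recall some facts from \cite{CF}. Let $W$ be the right-angled Coxeter group with generating set $\cV$, in which adjacent vertices commute. The graph product $M$ is generated by copies of the $M_v$, and copies at adjacent vertices commute. If $w=v_1\cdots v_n$ is reduced in $W$ and $a_i\in M_{v_i}\ominus\bC$, we call $a_1\cdots a_n$ a \emph{reduced word} of type $w$ and length $n$. The trace is determined by the requirement that reduced words of positive length have trace zero. We have
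\[
L^2(M)=\bigoplus_{w\in W}H_w,\qquad H_w\cong\bigotimes_{i=1}^n\big(L^2(M_{v_i})\ominus\bC\big),
\]
where $H_w$ is the closed span of the reduced words of type $w$. In particular, $A$ is the universal unital algebra generated by the $M_v$ subject to the commutation relations. Unital subalgebras $N_v\subset M_v$ generate their own graph product, and the conditional expectation onto it acts letter by letter on reduced words. Graph products preserve Connes embeddability \cite{Caspers}.

\subsection{Derivations and $L^2$-Betti numbers}\label{sec:der}

Put $\cN=M\ovt M^{\op}$ and $\cH=L^2(\cN)$. The bimodule structure $a\cdot\xi\cdot b=(a\otimes b)\xi$ commutes with right multiplication by $\cN$, and dimensions refer to this right action. Let $J$ be the antiunitary on $\cH$ with $J(a\otimes b)=b^*\otimes a^*$. A derivation is \emph{real} if $\delta(a^*)=J\delta(a)$. If $S$ is a standard semicircular element free from $M$, then $(a\otimes b)\#S=aSb$ extends to an isometry on $\cH$.

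Enumerate the direct summands $M_{n_i}(\bC)$ of $M_v$, with matrix units $e^i_{jk}$, and put $t_i=\tau(e^i_{11})$. The projection onto the $M_v$-central vectors of $\cH$ is
\begin{equation}\label{eq:pv}
p_v=\sum_i\frac1{n_i}\sum_{j,k}e^i_{jk}\otimes e^i_{kj},\qquad \tau(p_v)=\sum_it_i^2.
\end{equation}
It is also the element of least norm in the $\|\cdot\|_2$-closed convex hull of $\{u\otimes u^*:u\in\cU(M_v)\}$. The same formula for $M$ describes $\bigwedge_vp_v$, whose trace is $\beta^0:=\beta^0_{(2)}(A,\tau)$. Put $q_v=1-p_v$ and
\[
Z=\{\xi\in\cH^\cV: q_vq_w(\xi_v-\xi_w)=0\text{ for all }(v,w)\in\cE\},\qquad Z_0=\bigoplus_vp_v\cH\subset Z.
\]
The formula $\delta_\xi(a)=a\cdot\xi_v-\xi_v\cdot a$, for $a\in M_v$, defines a derivation on $A$ exactly when $\xi\in Z$. Indeed, the relation $[a,b]=0$ for $a\in M_v$, $b\in M_w$ imposes $[a,[b,\xi_v-\xi_w]]=0$. We have $\delta_\xi=0$ exactly when $\xi\in Z_0$, and constant tuples give the inner derivations. Thus $\beta_\cG=\dim\ker\bD$, where
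\begin{equation}\label{eq:D}
\bD\xi=\Big((p_v\xi_v)_{v\in\cV},\ \big(q_vq_w(\xi_v-\xi_w)\big)_{(v,w)\in\cE},\ \sum_v\xi_v\Big).
\end{equation}
The kernel of $\eta\mapsto(q_v\eta)_v$ has dimension $\beta^0$, so
\begin{equation}\label{eq:dimZ}
\dim Z-\dim Z_0=1-\beta^0+\beta_\cG.
\end{equation}

For any finitely presented tracial $*$-algebra, the space of all derivations into $\cH$ has dimension $1-\beta^0_{(2)}+\beta^1_{(2)}$, and
\begin{equation}\label{eq:CS}
\delta_0(x)\le1-\beta^0_{(2)}+\beta^1_{(2)}
\end{equation}
for every finite self-adjoint generating tuple $x$; see \cite{CS,HJKvan}. Derivations of finite dimensional von Neumann algebras are inner. Hence $\beta_\cG=\beta^1_{(2)}(A,\tau)$ when all $M_v$ are finite dimensional.

\subsection{Microstates}\label{sec:micro}

In this subsection $M$ is any tracial von Neumann algebra. A \emph{microstate} of size $n$ is a map $\rho\colon M_{\sa}\to M_n(\bC)_{\sa}$ with $\|\rho(a)\|\le\|a\|$. We put $\rho(a+ib)=\rho(a)+i\rho(b)$. A neighborhood $\cO$ of the law of $M$ is given by finitely many conditions
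\[
|\tr(\rho(a_1)\cdots\rho(a_k))-\tau(a_1\cdots a_k)|<\gamma,
\]
and $\Omega_n(\cO)$ is the set of microstates satisfying them. For a finite tuple $x$ in $M$, let $N_\eps(x,\cO,n)$ be the largest size of an $\eps$-separated subset of $\{\rho(x):\rho\in\Omega_n(\cO)\}$ for $\|\cdot\|_2$, and put
\[
P_\eps(x)=\inf_\cO\limsup_{n\to\infty}\frac{\log N_\eps(x,\cO,n)}{n^2},\qquad
\delta_0(x:M)=\limsup_{\eps\to0}\frac{P_\eps(x)}{|\log\eps|}.
\]
For self-adjoint $x$, Jung's packing formula \cite{JungLemma} gives $\delta_0(x)\ge\delta_0(x:M)$.

Define $h_\eps(x)$ like $P_\eps(x)$, using the orbit pseudometric $\inf_U\|X-UYU^*\|_2$. For $N\subset M$, the entropy $h(N:M)$ is the supremum of $h_\eps(x)$ over $\eps>0$ and finite tuples $x$ in $N$, and $h(M)=h(M:M)$. This is the definition of \cite{Hayes,HJKT} applied to the generating family $M_{\sa}$. We call $M$ strongly $1$-bounded when $h(M)<\infty$, whether or not it is diffuse. If $N\subset N'\subset M$ then $h(N:M)\le h(N')$, and $h(N')\le0$ when $N'$ has diffuse center \cite{Hayes}.

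We use two standard observations. First, let $D$ be a matrix over $M\odot M^{\op}$, written in terms of a finite tuple $y$. Substituting a tuple $X$ of $n\times n$ matrices for $y$, and letting $a\otimes b$ act by $Y\mapsto aYb$, gives a linear map $D_X$. If $X$ stays bounded and converges to $y$ in law, then $n^{-2}$ times the counting measure of the singular values of $D_X$ converges weakly to $\mu_D$, because the moments converge.

Second, let $F=zN$ be a sum of finitely many matrix summands of $N\subset M$. Let $y$ be a finite tuple in $N$ that contains the matrix units of $F$. Call a matrix tuple $X$ \emph{adapted to $F$} if there is a $*$-homomorphism $\pi\colon F\to M_n(\bC)$ such that
\[
X_i=\pi(zy_i)+X_i',\qquad X_i'\in(1-\pi(z))M_n(\bC)(1-\pi(z)),\qquad\|X_i\|\le\|y_i\|,
\]
with $X_i'=0$ when $y_i\in F$, and $X_i$ unitary when $y_i$ is unitary. Matrix units, contractions and unitaries lift from matrix ultraproducts. So if $\cO$ is small and $n$ is large, every $\rho(y)$ with $\rho\in\Omega_n(\cO)$ is as close as we wish to an adapted tuple. Let $K(X)$ be the group of unitaries that commute with $\pi(F)$ and act as the identity on the range of $1-\pi(z)$. It fixes $X$ under conjugation, and $K(X)\cong\prod_iU(m_i)$, where $m_i$ is the rank of $\pi(e^i_{11})$.

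\begin{lem}\label{lem:orbit}
Let $\beta^0=\sum_it_i^2$, where $t_i$ is the trace of a minimal projection in the $i$th matrix summand of $M$. If $h(M)<\infty$, then $\delta_0(x:M)\le1-\beta^0$ for every finite tuple $x$.
\end{lem}

\begin{proof}
Let $F$ be a finite sum of matrix summands of $M$. Add its matrix units to $x$, and let $X$ be an adapted tuple. In operator norm, an $\eps$-separated subset of $U(n)$ has at most $(C/\eps)^{n^2}$ elements, and $K=K(X)$ has such a subset with at least $(c/\eps)^{\dim K}$ elements \cite{Szarek}. Hence a family of cosets $UK$ at mutual distance at least $\eps$ has at most $C_1^{n^2}\eps^{\dim K-n^2}$ members. The orbit of $X$ is therefore covered by this many balls of radius $C_x\eps$. Since $n^{-2}\dim K$ approaches the sum of the $t_i^2$ belonging to $F$,
\[
P_{C_x'\eps}(x)\le h(M)+\log C_1+\Big(1-\sum_{F}t_i^2\Big)|\log\eps|.
\]
Divide by $|\log\eps|$, let $\eps\to0$, and then enlarge $F$.
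\end{proof}

\section{Fuglede--Kadison determinants and upper bounds on entropy}

In this section $M$ is a graph product, and $C$ denotes constants that depend only on $\cG$.

\subsection{The determinant for arbitrary traces}

The next proof refines the integrality argument of \cite{Luck}.

\begin{prop}\label{prop:det}
The matrix $\bD$ of \eqref{eq:D} satisfies $\int_{(0,\infty)}\log t\,d\mu_\bD(t)>-\infty$.
\end{prop}

\begin{proof}
We start with finite matrices. Suppose $T=\sum_jT_j$ is a finite sum, where $T_j$ has rank $r_j$ and $m_jT_j$ has integer entries for some $m_j\in\bN$. Expand a minor of $T$ multilinearly in its columns. A term with more than $r_j$ columns from $T_j$ vanishes, so the minor lies in $(\prod_jm_j^{-r_j})\bZ$. By the Cauchy--Binet formula,
\begin{equation}\label{eq:minor}
\text{the product of the nonzero singular values of }T\text{ is at least }\prod_jm_j^{-r_j}.
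\end{equation}

Next we build a model for $\bD$. Fix $v$, use the notation of \eqref{eq:pv}, and write $t_i=\sum_{l\in L_i}2^{-l}$ with $L_i\subset\{1,2,\dots\}$. Since $\sum_in_it_i\le1$, there are disjoint dyadic intervals $I(i,j,l)\subset[0,1)$ of length $2^{-l}$, for $j\le n_i$ and $l\in L_i$: place them from left to right in order of decreasing length. Index the standard basis of $(\bC^2)^{\otimes l}$ by the dyadic intervals of length $2^{-l}$. Let $e^{i,l}_{jj'}\in M_2(\bC)^{\otimes l}$ be the matrix unit indexed by $I(i,j,l)$ and $I(i,j',l)$. Then $e^i_{jj'}\mapsto\sum_{l\in L_i}e^{i,l}_{jj'}$ is a trace-preserving embedding of the atomic part of $M_v$ into $R=\bigotimes_\bN M_2(\bC)$. So we may compute $\mu_\bD$ in the graph product of copies of $R$.

Let $E=\bigoplus_\bN(\bZ/2)^2$. The tensor products of the matrices
\[
\begin{pmatrix}0&1\\1&0\end{pmatrix}^a\begin{pmatrix}1&0\\0&-1\end{pmatrix}^b,\qquad a,b\in\{0,1\},
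\]
form an orthonormal basis $(w_g)_{g\in E}$ of $L^2(R)$, with $w_gw_h=\pm w_{g+h}$. Thus $w_g\mapsto u_g\otimes w_g$ embeds $R$ into $L(E)\ovt R$. Let $G$ be the graph product of copies of $E$. We obtain copies of $R$ in $L(G)\ovt R^{\otimes\cV}$. They commute at adjacent vertices, and reduced words in them have trace zero, so they generate the graph product. In this model $2^le^{i,l}_{jj'}$ is a finite matrix over $\bZ G$. We identify the opposite algebra with the algebra itself by inversion and transposition.

Define $p_v^{(k)}$ by replacing $e^i_{jj'}$ with $\sum_{l\le k}e^{i,l}_{jj'}$ in \eqref{eq:pv}. These projections increase to $p_v$, and
\[
\tau(p_v-p_v^{(k)})\le\sum_i2t_i2^{-k}\le2^{1-k}.
\]
Only indices with $t_i\ge2^{-k}$ contribute to $p_v^{(k)}$. Their sizes $n_i$ add up to at most $2^k$, so they take at most $2^{(k+1)/2}$ distinct values. The product of these values and $4^k$ is a common denominator for $p_v^{(k)}$.

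Let $\bD_k$ be \eqref{eq:D} with $p_v^{(k)}$ in place of $p_v$, and put $\bD_0=0$. It follows that there are positive integers $m_k$ such that $m_k(\bD_k-\bD_{k-1})$ is a matrix over $\bZ[G\times G]$ and
\[
\log m_k\le Ck2^{k/2},\qquad\rk(\bD_k-\bD_{k-1})\le C2^{-k}.
\]
For fixed $k$, the matrices $\bD_1,\dots,\bD_k$ involve only a graph product of finite groups, which is residually finite \cite{Green}. Pass to the regular representations of its quotients by a decreasing chain of finite index normal subgroups with trivial intersection. Spectral measures converge weakly, and normalized ranks converge by L\"uck's approximation theorem \cite{Luck}. The function equal to $\log t$ for $t>0$ and to $0$ at $t=0$ is upper semicontinuous. Hence \eqref{eq:minor} gives
\[
\int_{(0,\infty)}\log t\,d\mu_{\bD_k}(t)\ge-\sum_{j\le k}\rk(\bD_j-\bD_{j-1})\log m_j\ge-C\sum_{j\ge1}j2^{-j/2}.
\]
The $\bD_k$ are uniformly bounded and converge to $\bD$ in $L^2$. A second use of semicontinuity finishes the proof.
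\end{proof}

\subsection{Covering the microstate space}

We adapt the iteration of Jung \cite{JungRank}, in the form given in \cite{HJKvan}. Our variables are unitaries that conjugate the vertex algebras, so no finite presentation is needed.

\begin{prop}\label{prop:upper}
If $\beta_\cG=0$ and $h(M_v:M)<\infty$ for all $v$, then $h(M)<\infty$.
\end{prop}

\begin{proof}
We may assume that $M$ is Connes embeddable. Let $\eps_0>0$ be a small constant depending only on $\cG$. Put $\eps_{k+1}=\eps_k^{6/5}$ and $\nu_k=\mu_\bD([0,\eps_k^{1/4}])+\eps_k$. The measure $\mu_\bD$ has no atom at $0$. Summing a geometric series and using Proposition \ref{prop:det}, we get
\begin{equation}\label{eq:summable}
\sum_k\nu_k|\log\eps_k|\le24\int_{(0,1)}|\log t|\,d\mu_\bD(t)+\sum_k\eps_k|\log\eps_k|<\infty.
\end{equation}
Since $A$ is $\|\cdot\|_2$-dense in $M$, it suffices to bound $h_\eps(x)$ uniformly over $\eps>0$ and tuples $x=(x_v)_v$, where $x_v$ is a finite tuple of contractions in $M_v$. Fix $x$ and $\eps$, and choose $k_0$ with $4\eps_{k_0}\sqrt{\#x}<\eps$.

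\emph{Step 1: passing to unitaries.} Approximate $p_v$ in $L^2$ in two ways: by a convex combination $\theta_v$ of tensors $u\otimes u^*$ with $u\in\cU(M_v)$, and by the part $p'_v$ of \eqref{eq:pv} coming from a finite sum $F_v$ of matrix summands. Define $\bD'$ from \eqref{eq:D} by using $p'_v$ in the first block and $1-\theta_v$ for $q_v$ in the second. We choose the approximations so that $\mu_{\bD'}([0,\eps_k^{1/4}])<\nu_k$ for $k\le k_0$. Let $y_v$ consist of $x_v$, the unitaries occurring in $\theta_v$, and the matrix units of $F_v$.

Let $\gamma>0$. For small $\cO$ and large $n$, there is a list of at most $\exp(n^2(1+\sum_vh(M_v:M)))$ tuples $X^0=(X_v^0)_v$, with $X_v^0$ adapted to $F_v$, such that every $\rho\in\Omega_n(\cO)$ satisfies
\begin{equation}\label{eq:class}
\|\rho(y_v)-U_vX_v^0U_v^*\|_2<\gamma\qquad(v\in\cV)
\end{equation}
for some $X^0$ on the list and some $U\in U(n)^\cV$. Fix $X^0$, and let $\cU$ be the set of $U$ for which \eqref{eq:class} holds with some $\rho\in\Omega_n(\cO)$. Take $\gamma$ and $\cO$ so small that $4\gamma\sqrt{\#\cV}<\eps$ and that every $X=(U_vX_v^0U_v^*)_v$ with $U\in\cU$ has the following properties.
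\begin{enumerate}[(a)]
\item For $k\le k_0$, the operator $|\bD'_X|$ has at most $\nu_kn^2$ eigenvalues in $[0,\eps_k^{1/4}]$.
\item If $(v,w)\in\cE$ and $a,b$ are entries of $X_v,X_w$, then $\|[a,b]\|_2\le\eps_{k_0}^2$.
\end{enumerate}
The compact group $U(n)\times\prod_vK(X_v^0)$ acts isometrically on $(\cU,\|\cdot\|_2)$, the first factor by simultaneous left multiplication and the others by right multiplication. Let $d$ be the distance between orbits.

\emph{Step 2: linearization.} Let $k<k_0$ and $r=\eps_k$. Fix $U\in\cU$ with associated tuple $X$, and let $U'\in\cU$ satisfy $d(U,U')\le r$. Replace $U'$ by a point of its orbit closest to $U$. Write $U_v'U_v^*=W_v=1+Y_v$, so that $\|Y\|_2\le r$. We claim that every entry of $\bD'_XY$ has $L^1$-norm at most $Cr^2$.

Differentiating the distance along the orbit gives $\sum_v(W_v-W_v^*)=0$, and shows that $W_v-W_v^*$ is orthogonal to the Lie algebra of $K(X_v)$. The map $(p'_v)_X$ is the orthogonal projection onto the complexification of this Lie algebra, and it is an $L^1$-contraction. Since $2Y_v=W_v-W_v^*-Y_v^*Y_v$, the claim holds for the first and third blocks.

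Now let $a,b$ be unitary entries of $X_v,X_w$ with $(v,w)\in\cE$. Write $\equiv$ for equality up to $Cr^2$ in $L^1$. Then $\|W_vaW_v^*-a\|_2\le2r$ and $W_vaW_v^*\equiv a+[Y_v,a]$, and likewise for $b$. Applying (b) to $U$ and $U'$ gives
\[
0\equiv[W_vaW_v^*,W_wbW_w^*]\equiv[[Y_v,a],b]+[a,[Y_w,b]]\equiv[a,[b,Y_v-Y_w]].
\]
Multiplying on the right by $b^*a^*$ yields $(1-\Ad a)(1-\Ad b)(Y_v-Y_w)\equiv0$. Averaging over $a$ and $b$ proves the claim.

\emph{Step 3: covering.} Each entry $T$ of $\bD'_XY$ also has operator norm at most $C$. Cutting its singular values at $r$ gives $T=T_1+T_2$, where $\|T_1\|_2\le Cr^{3/2}$ and $T_2$ has rank at most $m=\lfloor Crn\rfloor$. Factor $T_2$ as a product of an $n\times m$ and an $m\times n$ matrix of bounded norms, and take volumetric nets of mesh $r^{3/2}$ for the factors. This covers the possible values of $\bD'_XY$ by $\exp(Cr|\log r|n^2)$ balls of $L^2$-radius $Cr^{3/2}$.

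Let $Q$ be the spectral projection of $|\bD'_X|$ for $[0,r^{1/4}]$. By (a), the possible values of $QY$ are covered by $(3r^{-1/4})^{2\nu_kn^2}$ balls of radius $r^{5/4}$. If $Y,Y'$ lie in the same ball of both covers, then
\[
\|Y-Y'\|_2\le2r^{5/4}+r^{-1/4}\|\bD'_X(Y-Y')\|_2\le Cr^{5/4}\le\eps_{k+1},
\]
provided $\eps_0$ is small enough. So every subset of $\cU$ of $d$-diameter at most $\eps_k$ splits into at most $\exp(C\nu_k|\log\eps_k|n^2)$ sets of diameter at most $\eps_{k+1}$.

The set $\cU$ splits into at most $\exp(Cn^2)$ sets of diameter at most $\eps_0$. Iterate down to $\eps_{k_0}$. Microstates attached by \eqref{eq:class} to the same final set have tuples $\rho(x)$ at orbit distance at most $2\eps_{k_0}\sqrt{\#x}+2\gamma\sqrt{\#\cV}<\eps$. Therefore
\[
h_\eps(x)\le C+\sum_vh(M_v:M)+C\sum_k\nu_k|\log\eps_k|.
\]
By \eqref{eq:summable} this bound is finite, and it does not depend on $x$ or $\eps$.
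\end{proof}

\section{Deformations and lower bounds on entropy}

The following is a version of Shlyakhtenko's estimate \cite{ShlLower}. We include a proof because we need $L^2$ coefficients, an $o(t)$ remainder, and microstates that extend to all of $M$.

\begin{prop}\label{prop:lower}
Let $M$ be a Connes embeddable tracial von Neumann algebra, let $x\in M_{\sa}^r$, and let $\Xi$ be an $r\times m$ matrix of $J$-fixed vectors of $\cH$. Let $S_1,S_2,\dots$ be a free semicircular system. Suppose there are trace-preserving embeddings $\alpha_t\colon M\to M*W^*(S_1,S_2,\dots)$, $t>0$, with
\[
\Big\|\alpha_t(x_i)-x_i-t\sum_{l=1}^m\Xi_{il}\#S_l\Big\|_2=o(t)\qquad(t\to0)
\]
for all $i$. Then $\delta_0(x:M)\ge\rk\Xi$.
\end{prop}

\begin{proof}
Fix $0<d<\rk\Xi$ and $\sigma>0$ with $\mu_\Xi((\sigma,\infty))>d$. Put $R=\|\Xi\|_2+1$ and $C=\sigma^{-1}\sqrt{e/d}$. Let $0<\eta<\min(1,1/(4C))$. Choose a matrix $\Xi'$ over $M\odot M^{\op}$ with $J$-fixed entries, such that $\|\Xi-\Xi'\|_2<\eta$ and $\mu_{\Xi'}((\sigma,\infty))>d$. Write it in terms of a linearly independent self-adjoint tuple $y$, and put $\Xi'_\rho=\Xi'_{\rho(y)}$. This map preserves self-adjoint tuples. For all small $t$,
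\[
\|\alpha_t(x)-x-t\,\Xi'\#S\|_2<2\eta t,\qquad\|\alpha_t(x)-x\|_2<Rt.
\]

Fix such a $t$ and a neighborhood $\cO$. For each of the finitely many $a\in M_{\sa}$ occurring in $x$ or $\cO$, approximate $\alpha_t(a)$ in $L^2$ by a self-adjoint polynomial in elements of $M_{\sa}$ and the $S_l$. Given a microstate $\rho$, evaluate this polynomial on $\rho$ and on independent GUE matrices $G_l$, and truncate to $[-\|a\|,\|a\|]$ by functional calculus. Call the result $\rho'(a)$, and put $\rho'(a)=0$ for all other $a$. Suppose the approximations are close enough. By asymptotic freeness \cite{Voi}, there is $\cO'$ such that for large $n$ and every $\rho\in\Omega_n(\cO')$, with probability at least $1/2$,
\begin{equation}\label{eq:good}
\rho'\in\Omega_n(\cO),\qquad\|\rho'(x)-\rho(x)-t\,\Xi'_\rho G\|_2<3\eta t,\qquad\|\rho'(x)-\rho(x)\|_2<Rt.
\end{equation}

After shrinking $\cO'$, the map $\Xi'_\rho$ has at least $k=\lceil dn^2\rceil$ singular values above $\sigma$. Its restriction to self-adjoint tuples is a real linear map with the same singular values. The coordinates of $G$ in an orthonormal basis are independent Gaussians of variance $n^{-2}$. Project onto $k$ of these singular directions and bound the Gaussian density by its maximum. The probability that $\Xi'_\rho G$ lies in a given ball of radius $4\eta$ is then at most
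\[
\Big(\frac{n^2}{2\pi\sigma^2}\Big)^{k/2}\Big(\frac{2\pi e}{k}\Big)^{k/2}(4\eta)^k\le(4C\eta)^{dn^2}.
\]
So the tuples $\rho'(x)$ satisfying \eqref{eq:good} contain an $\eta t$-separated set of size at least $\frac12(4C\eta)^{-dn^2}$. Doing this around each point of a $3Rt$-separated set of tuples $\rho(x)$ gives
\[
P_{\eta t}(x)\ge P_{3Rt}(x)+d\,|\log(4C\eta)|
\]
for all small $t$. Connes embeddability gives $P_\eps(x)\ge0$. By iteration,
\[
\delta_0(x:M)\ge d\,\frac{|\log(4C\eta)|}{\log(3R/\eta)}.
\]
Let $\eta\to0$, and then let $d\to\rk\Xi$.
\end{proof}

\section{Integrating derivations of graph products}

\subsection{Kernel vectors with exponential decay}

We write $y^{(n)}$ for the component of $y$ of length $n$.

\begin{lem}\label{lem:decay}
Let $Q$ be a graph product of tracial von Neumann algebras $Q_v$. Let $D$ be a matrix with $k$ columns over the algebra generated by the $Q_v$, and let $P\in M_k(Q)$ be its kernel projection. There is a constant $C_D$ such that for every $\eps\in(0,1)$ some $T\in M_k(Q)$ satisfies
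\[
0\le T\le P,\qquad(\Tr\otimes\tau)(P-T)\le C_D\eps,\qquad\|T_{ij}^{(n)}\|_2\le(1-\eps)^{n/2}\quad\text{for all }i,j,n.
\]
\end{lem}

\begin{proof}
Give $\widetilde Q_v=Q_v\oplus Q_v$ the weights $1-\eps$ and $\eps$, and embed $Q_v$ diagonally. Let $z_v=(1,0)$ and $N_v=Q_v\oplus\bC$. The graph products $Q$ and $N$ are subalgebras of the graph product $\widetilde Q$. For $a\in Q_v$ put $a'=az_v\in N_v$.

Write the entries of $D$ as linear combinations of monomials $a_s\cdots a_1$ with $a_j\in Q_{v_j}$. Let $D'$ be obtained by replacing each $a_j$ with $a_j'$. Let $P_0\in M_k(N)$ be the projection onto the vectors $\xi\in L^2(\widetilde Q)^k$ such that
\[
(1-z_{v_j})a'_{j-1}\cdots a'_1\xi_l=0
\]
for each of these monomials and all $j,l$. Each condition has codimension at most $\eps$, so $1-P_0$ has trace at most $C_D\eps$. For such $\xi$, induction on $j$ gives $a_j\cdots a_1\xi_l=a_j'\cdots a_1'\xi_l$. Thus $DP_0=D'P_0$. Consequently $P_1=P\wedge P_0$ is also the meet of $P_0$ with the kernel projection of $D'$, and so $P_1\in M_k(N)$.

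Put $T=E_Q(P_1)$. The first two assertions follow, since $P_1\le P$ and $P-P_1$ has trace at most $C_D\eps$. For $a\in Q_v\ominus\bC$ we have $E_{N_v}(a)=a'$ and $\|a'\|_2^2=(1-\eps)\|a\|_2^2$. Hence $\|E_N(y)\|_2=(1-\eps)^{n/2}\|y\|_2$ for every $y\in L^2(Q)$ of length $n$. For such $y$,
\[
|\ip{T_{ij},y}|=|\ip{(P_1)_{ij},E_N(y)}|\le(1-\eps)^{n/2}\|y\|_2.\qedhere
\]
\end{proof}

To turn this into decay in operator norm we use a Haagerup inequality. Inequalities of this type for graph products are due to Caspers, Klisse and Larsen \cite{CKL}. We prove the crude form that we need.

\begin{lem}\label{lem:RD}
If the $Q_v$ are finite dimensional, there is $C$ such that $\|x\|\le C(n+1)^{3\#\cV/2}\|x\|_2$ for all $x\in Q$ of length $n$.
\end{lem}

\begin{proof}
To multiply reduced words of types $w$ and $w'$, repeatedly bring together a letter $a$ of the first and a letter $b$ of the second that belong to the same vertex, and write $ab=\tau(ab)+(ab-\tau(ab))$. This expresses the product of $x_w\in H_w$ and $y_{w'}\in H_{w'}$ as a sum over distinct factorizations
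\[
w=s\kappa u,\qquad w'=u^{-1}\kappa t.
\]
Here $\kappa$ is a product of distinct commuting generators, and these two products and $s\kappa t$ are reduced. The corresponding term lies in $H_{s\kappa t}$. It is obtained by contracting $H_u$ against $H_{u^{-1}}$ with the trace, and then applying a fixed linear map $H_\kappa\otimes H_\kappa\to H_\kappa$. The contraction is a product of two Hilbert--Schmidt matrices. There are finitely many $\kappa$, and each $H_\kappa$ is finite dimensional. So the term has norm at most $C\|x_w\|_2\|y_{w'}\|_2$.

For finite sums of reduced words $y$ and $z$, it follows that
\[
|\ip{xy,z}|\le C\sum_\kappa\sum_{s,u,t}\|x_{s\kappa u}\|_2\,\|y_{u^{-1}\kappa t}\|_2\,\|z_{s\kappa t}\|_2,
\]
where all three products are reduced and $|s|,|u|\le n$. The inner sum is the trace of a product of three matrices, so it is at most the product of their Hilbert--Schmidt norms. A prefix of a given element of $W$ is determined by how often each generator occurs in it. There are therefore at most $(n+1)^{\#\cV}$ prefixes of length at most $n$. The three Hilbert--Schmidt norms are thus at most $(n+1)^{\#\cV/2}$ times $\|x\|_2$, $\|y\|_2$ and $\|z\|_2$, respectively.
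\end{proof}

We return to an arbitrary graph product $M$ and the notation of Section \ref{sec:der}. The algebra $\cN$ is a graph product over the join of two copies of $\cG$, and its length is the total length in the two tensor factors. Call $\xi\in Z$ \emph{smooth} if all $\xi_v^{(n)}$ belong to $A\odot A^{\op}$ and $\sum_nn^k\|\xi_v^{(n)}\|<\infty$ for all $k$ and $v$.

\begin{prop}\label{prop:smooth}
The smooth vectors $\xi$ with $J\xi=-\xi$ generate a dense right $\cN$-submodule of $Z$.
\end{prop}

\begin{proof}
Let $Q_v\subset M_v$ be the unital algebra generated by finitely many matrix summands. Let $p_v'$ be the corresponding part of \eqref{eq:pv}, and put $q_v'=1-p_v'\ge q_v$. The kernel of
\[
D\xi=\big(q_v'q_w'(\xi_v-\xi_w)\big)_{(v,w)\in\cE}
\]
lies in $Z$. Its codimension in $Z$ is at most $\sum_{(v,w)\in\cE}\tau(q_v'q_w'-q_vq_w)$, which can be made arbitrarily small. Apply Lemmas \ref{lem:decay} and \ref{lem:RD} to $D$ over $Q\ovt Q^{\op}$. We obtain matrices $T$ whose columns are smooth vectors of $Z$, and which approximate the projection onto $Z$ in $L^2$. So smooth vectors generate a dense submodule.

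Finally, $J$ commutes with each $p_v$ and preserves length and operator norm. A smooth $\xi$ is therefore a complex combination of the smooth vectors $\xi-J\xi$ and $i(\xi+J\xi)$, on which $J=-1$.
\end{proof}

\subsection{The flow of a smooth derivation}

The generator below is the one proposed in \cite{ShlLower}. The last step of the proof is a form of a theorem of Bratteli and Robinson \cite{BR}.

\begin{thm}\label{thm:flow}
Let $\xi\in Z$ be smooth with $J\xi=-\xi$, and let $S$ be a standard semicircular element. There is a pointwise $\|\cdot\|_2$-continuous group $(\alpha_t)_{t\in\bR}$ of trace-preserving automorphisms of $M*W^*(S)$ such that
\[
\|\alpha_t(a)-a-t\,\delta_\xi(a)\#S\|_2=o(t)\qquad(a\in A).
\]
\end{thm}

\begin{proof}
Write $\delta=\delta_\xi$, which is a real derivation. Let $L$ be the length operator on $H=L^2(M)$. We say that an operator between graded spaces has degree $j$ if it shifts the grading by $j$.

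\emph{Step 1: decomposing $\delta$.} Fix a reduced expression $v_1\cdots v_n$ for each element of $W$. On the corresponding reduced words put
\[
d_v(a_1\cdots a_n)=\sum_{i:\,v_i=v}\big(a_1\cdots a_i\otimes a_{i+1}\cdots a_n-a_1\cdots a_{i-1}\otimes a_i\cdots a_n\big),
\]
and put $d_v(1)=0$. The Leibniz rule gives $\delta(a)=\sum_vd_v(a)\xi_v$, with products taken in $\cN$. The map $d_v$ has degree $0$. Cuts at different positions, and cuts of words of different types, are orthogonal. Hence $\|d_v(a)\|_2\le2\|L^{1/2}a\|_2$.

Right multiplication by $\xi_v^{(n)}$ changes length by at most $n$. It is thus a sum of $2n+1$ homogeneous operators, each of norm at most $\|\xi_v^{(n)}\|$. Therefore $\delta=\sum_{j\in\bZ}\delta_j$, where $\delta_j$ has degree $j$ and
\begin{equation}\label{eq:cj}
\|\delta_j(a)\|_2\le c_j\|L^{1/2}a\|_2,\qquad\sum_j(|j|+2)^2c_j<\infty.
\end{equation}
In particular $A\odot A$ lies in the domain of $\delta^*$. The vector $\zeta=\delta^*(1\otimes1)$ is self-adjoint because $\delta$ is real. For $a,b,c\in A$,
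\begin{equation}\label{eq:adjoint}
\begin{aligned}
\delta^*(ab\otimes c)&=a\,\delta^*(b\otimes c)-(\id\otimes\tau)(\delta(a)\cdot b)\,c,\\
\delta^*(1\otimes b)&=\zeta b-(\tau\otimes\id)(\delta(b)).
\end{aligned}
\end{equation}
To see this, pair with $y\in A$ and apply the Leibniz rule to $\delta(a^*y)$ and $\delta(yb^*)$, respectively.

\emph{Step 2: a skew-adjoint operator.} Put $\widetilde M=M*W^*(S)$. We use the Fock space model \cite{ShlA}
\[
L^2(\widetilde M)=\cF=\bigoplus_{k\ge0}H^{\otimes(k+1)}.
\]
Here $M$ acts on the first leg, $S=\ell+\ell^*$ with $\ell\eta=1\otimes\eta$, and the trace vector is $1\in H$. The $*$-algebra $\cC$ generated by $A$ and $S$ corresponds to the span of the spaces $A^{\odot(k+1)}$. Define $\partial\colon\cC\to\cF$ by
\[
\partial(b_0\otimes\cdots\otimes b_k)=\sum_{i=0}^kb_0\otimes\cdots\otimes\delta(b_i)\otimes\cdots\otimes b_k,
\]
and define $\partial_j$ in the same way from $\delta_j$. Let $\Lambda\ge1$ act on $H^{\otimes(k+1)}$ as $k+1$ plus the total length. Then $\cC$ is a core for $\Lambda$, and $\partial_j$ has degree $j+1$ for $\Lambda$. By \eqref{eq:cj} and Cauchy--Schwarz, $\partial_j$ has norm at most $c_j\lambda$ on the $\lambda$-eigenspace of $\Lambda$. Since $\lambda\le(|j|+2)(\lambda+j+1)$ whenever $\lambda+j+1\ge1$, we get for $\eta\in\cC$
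\[
\|\partial_j\eta\|\le c_j\|\Lambda\eta\|,\quad\|\partial_j^*\eta\|\le(|j|+2)c_j\|\Lambda\eta\|,\quad|\ip{\partial_j\eta,\eta}|\le(|j|+2)c_j\|\Lambda^{1/2}\eta\|^2.
\]
So $T=\partial-\partial^*$ is a skew-symmetric operator on $\cC$ with $\|T\eta\|\le C\|\Lambda\eta\|$ and
\[
|\operatorname{Re}\ip{T\eta,\Lambda\eta}|=\Big|\sum_j(j+1)\operatorname{Re}\ip{\partial_j\eta,\eta}\Big|\le C\|\Lambda^{1/2}\eta\|^2.
\]
These are the hypotheses of Nelson's commutator theorem \cite[Theorem X.37]{RS}. Hence the closure $\overline T$ is skew-adjoint.

\emph{Step 3: $T$ is a derivation.} Let $\eta=b_0\otimes b_1\otimes\cdots\otimes b_k\in\cC$ and $a\in A$. By \eqref{eq:adjoint},
\[
T(a\eta)-aT(\eta)=(\delta(a)\cdot b_0)\otimes b_1\otimes\cdots\otimes b_k+(\id\otimes\tau)(\delta(a)\cdot b_0)\,b_1\otimes\cdots\otimes b_k,
\]
where the second term is absent if $k=0$. The two terms are the creation and annihilation parts of $(\delta(a)\#S)\eta$. Next, $\delta(1)=0$ gives $[\partial,\ell]=0$ and $[\partial^*,\ell^*]=0$. Therefore
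\begin{align*}
T(S\eta)-ST(\eta)&=[\partial,\ell^*]\eta-[\partial^*,\ell]\eta\\
&=-\big((\tau\otimes\id)(\delta(b_0))+\delta^*(1\otimes b_0)\big)\otimes b_1\otimes\cdots\otimes b_k=-\zeta\eta.
\end{align*}
Since $T(1)=0$, it follows that $T\colon\cC\to L^2(\widetilde M)$ is the derivation with $T(a)=\delta(a)\#S$ and $T(S)=-\zeta$. It preserves adjoints, and $\tau\circ T=0$ by skew-symmetry.

\emph{Step 4: automorphisms.} For self-adjoint $y\in\cC$ and a polynomial $f$, we have
\[
\tau(T(y)f'(y))=\tau(T(f(y)))=0.
\]
By uniform approximation, $\ip{Ty,y_-}=0$, where $y_-$ is the negative part of $y$. The map $y\mapsto y_-$ is $L^2$-continuous, so this identity extends to self-adjoint $y$ in the domain of $\overline T$. Suppose $s\in\bR$ and $y-s\overline Ty\ge0$. Then $y$ is self-adjoint, and pairing with $y_-$ gives $-\|y_-\|_2^2\ge0$. So the resolvents $(1-s\overline T)^{-1}$ preserve the positive cone, and hence so do the unitaries $\alpha_t=e^{t\overline T}$.

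The same argument applies to matrices over $\cC$. As $\alpha_t(1)=1$, each $\alpha_t$ restricts to a trace-preserving unital completely positive map of $\widetilde M$, with completely positive inverse $\alpha_{-t}$. Such a map is an automorphism. The expansion at $t=0$ holds because $A$ lies in the domain of $\overline T$.
\end{proof}

\section{Integrating cocycles of finitely presented groups}

Let $\Gamma$ have a finite presentation with generating set $\Sigma$. A cocycle $c\colon\Gamma\to\ell^2(\Gamma)$ satisfies $c(gh)=c(g)+\lambda_gc(h)$. We write $c(g,h)$ for the value of $c(g)$ at $h$. Restriction to $\Sigma$ identifies the cocycles with a closed subspace $Z^1\subset\ell^2(\Sigma\times\Gamma)$. It is invariant under right translations and has dimension $1-\beta^0_{(2)}(\Gamma)+\beta^1_{(2)}(\Gamma)$. Let $P$ be the orthogonal projection onto $Z^1$, and let $1_{s,h}$ denote the standard basis vectors.

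\subsection{Lipschitz cocycles}

By a \emph{conditionally negative definite} function we mean a function $\psi\colon\Gamma\to[0,\infty)$ such that $\psi(g^{-1}h)=\|\phi(g)-\phi(h)\|^2$ for some map $\phi$ into a Hilbert space. Its square root is symmetric and subadditive.

\begin{defn}
A real-valued cocycle $c$ is \textbf{Lipschitz} if there is a constant $C$ such that
\[
\sum_{s\in\Sigma}\sum_{h\in\Gamma}c(s,h)^2\,\psi(h)\le C\max_{s\in\Sigma}\psi(s)
\]
for every bounded conditionally negative definite function $\psi$.
\end{defn}

\begin{prop}\label{prop:lipschitz}
For every $s_0\in\Sigma$, the vector $P1_{s_0,e}$ is a norm limit of Lipschitz cocycles.
\end{prop}

\begin{proof}
The space $Z^1$ is cut out by one linear equation with integer coefficients for each relator and each $g\in\Gamma$. There are finitely many relators. So there is a finite symmetric set $F\ni e$ such that the equations at $g$ involve only coordinates in $\Sigma\times Fg$.

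Let $\Psi$ be the convex set of bounded conditionally negative definite functions that are at most $1$ on $\Sigma$. Fix $\eps>0$ and $\psi\in\Psi$. Let $\phi_1,\phi_2$ be independent centered Gaussian fields on $\Gamma$ with $\phi_i(e)=0$ and $\bE|\phi_i(g)-\phi_i(h)|^2=\psi(gh^{-1})$. Let $U_1,U_2$ be uniform on $[0,1]$, independent of each other and of the fields. Partition $\Gamma$ into the level sets of
\[
g\mapsto\big(\lfloor\eps\phi_1(g)+U_1\rfloor,\lfloor\eps\phi_2(g)+U_2\rfloor\big).
\]
The law of this random partition $\omega$ is invariant under right translations. Write $g\sim h$ if $g$ and $h$ lie in the same cell. If $N$ is a standard Gaussian variable, then
\begin{equation}\label{eq:partition}
\bP(h\not\sim e)\le2\eps\sqrt{\psi(h)},\qquad\psi(h)\,\bP(h\sim e)\le\psi(h)\,\bP\big(\eps\sqrt{\psi(h)}\,|N|<1\big)^2\le\eps^{-2}.
\end{equation}
Call $h$ \emph{good} if $F^2h$ lies in one cell. Since $\sqrt\psi$ is at most the word length, $\#\Sigma\cdot\bP(e\text{ is not good})\le C_0\eps$, with $C_0$ depending only on the presentation.

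Let $P_\omega$ be the projection onto the vectors of $Z^1$ that are supported on $\Sigma\times\{\text{good points}\}$. The restriction of such a vector to a cell is again in $Z^1$. Indeed, if $Fg$ contains a good point then it lies in one cell, and otherwise the vector vanishes on $\Sigma\times Fg$. Hence $P_\omega$ commutes with restriction to cells. In particular $\xi_\omega=P_\omega1_{s_0,e}$ is supported on the cell of $e$.

Bounded equivariant random operators on $\ell^2(\Sigma\times\Gamma)$ form a von Neumann algebra, a matrix algebra over a crossed product, with finite trace $T\mapsto\bE\sum_s\ip{T_\omega1_{s,e},1_{s,e}}$. In it, $P_\omega$ is the meet of $P$ with a projection whose complement has trace at most $C_0\eps$. So $P-P_\omega$ is a projection of trace at most $C_0\eps$. The real cocycle $c=\bE\xi_\omega$ therefore belongs to
\[
\cK_\eps=\{c\in Z^1:\ c\text{ is real},\ \|c-P1_{s_0,e}\|^2\le C_0\eps\}.
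\]
By Cauchy--Schwarz, $c(s,h)^2\le\bP(h\sim e)\,\bE[\xi_\omega(s,h)^2]$. Together with \eqref{eq:partition} and $\|\xi_\omega\|\le1$, this gives
\[
f(c,\psi):=\sum_{s,h}c(s,h)^2\psi(h)\le\eps^{-2}.
\]

The set $\cK_\eps$ is convex, weakly compact, and independent of $\psi$. The function $f$ is convex and weakly lower semicontinuous in $c$, and affine in $\psi$. By Fan's minimax theorem \cite{Fan},
\[
\min_{c\in\cK_\eps}\sup_{\psi\in\Psi}f(c,\psi)=\sup_{\psi\in\Psi}\min_{c\in\cK_\eps}f(c,\psi)\le\eps^{-2}.
\]
By homogeneity in $\psi$, a minimizer on the left is Lipschitz. Now let $\eps\to0$.
\end{proof}

\subsection{The stochastic deformation}\label{sec:SDE}

Let $c^1,\dots,c^m$ be Lipschitz cocycles, and view $c=(c^l)_l$ as a cocycle into $\cK=\ell^2_\bR(\Gamma)^m$. We first construct a deformation in an auxiliary crossed product. We then use the Lipschitz condition to show that it lies in a free product. This order of argument is modeled on the Yamada--Watanabe principle for classical stochastic equations.

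Let $B$ be the free Gaussian algebra over $L^2(\bR_+)\otimes\cK$. It is generated by free Brownian motions $S_t(\xi)$, $\xi\in\cK$, with filtration $(B_t)$. We use the free stochastic calculus of \cite{BS}: the It\^o isometry, the operator norm bound for stochastic integrals, and the product rule with $dS(\xi)\,a\,dS(\eta)=\ip{\xi,\eta}\tau(a)\,dt$.

\begin{lem}\label{lem:rotate}
Let $(\xi_j)$ be orthonormal in $\cK$, and let $w^j$ be adapted norm-continuous unitary processes. The processes $\int_0^t(w^j_r)^*\,dS_r(\xi_j)\,w_r^j$ have the same joint law as the $S_t(\xi_j)$. Their increments after time $t$ generate an algebra free from $B_t$.
\end{lem}

\begin{proof}
Suppose $B_t,N_1,N_2,\dots$ are free and $w_j\in\cU(B_t)$. The algebras $B_t\vee N_j$ are free over $B_t$, and each $w_j^*N_jw_j$ is free from $B_t$. Hence $B_t,w_1^*N_1w_1,w_2^*N_2w_2,\dots$ are free. Applying this on successive intervals proves the lemma for finitely many step processes. The general case follows by norm approximation.
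\end{proof}

Put $\kappa(g)=\|c(g)\|^2$. Let $v_t(g)$ be the free unitary Brownian motion that is the unique solution of
\begin{equation}\label{eq:SDE}
dv_t(g)=i\,dS_t(c(g))\,v_t(g)-\tfrac12\kappa(g)v_t(g)\,dt,\qquad v_0(g)=1.
\end{equation}
By Lemma \ref{lem:rotate}, there is a trace-preserving endomorphism $\sigma_g$ of $B$ with
\[
\sigma_g(S_t(\xi))=\int_0^tv_r(g)^*\,dS_r(\lambda_g\xi)\,v_r(g).
\]
It maps $B_t$ into $B_t$. By the product rule, $y_t=v_t(g)\sigma_g(v_t(h))$ satisfies
\[
dy_t=i\,dS_t\big(c(g)+\lambda_gc(h)\big)y_t-\Big(\tfrac12\kappa(g)+\tfrac12\kappa(h)+\ip{c(g),\lambda_gc(h)}\Big)y_t\,dt.
\]
This is \eqref{eq:SDE} for $gh$. So
\begin{equation}\label{eq:cocycle}
v_t(gh)=v_t(g)\,\sigma_g(v_t(h)).
\end{equation}
Substituting \eqref{eq:cocycle} into the definition of $\sigma$ gives $\sigma_g\sigma_h=\sigma_{gh}$. Since $\sigma_e=\id$, we have an action of $\Gamma$ on $B$. By \eqref{eq:cocycle}, the formula $\theta_t(u_g)=v_t(g)u_g$ defines a trace-preserving embedding $\theta_t\colon L(\Gamma)\to B\rtimes_\sigma\Gamma$.

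Let $(1_{l,h})$ be the standard basis of $\cK$. Put $X_t^{l,h}=\sigma_h(S_t(1_{l,e}))$, and let $\widetilde B\subset B$ be the von Neumann algebra these generate. By Lemma \ref{lem:rotate}, the $X^{l,h}$ are freely independent free Brownian motions. Also $\sigma_g(X^{l,h}_t)=X_t^{l,gh}$. Thus $\sigma$ restricts to a free Bernoulli shift on $\widetilde B$, and
\[
\cL:=\widetilde B\rtimes\Gamma=L(\Gamma)*\cS,\qquad\cS=W^*(X_t^{l,e}:t\ge0,\ l\le m).
\]

\begin{thm}\label{thm:SDE}
For all $t\ge0$ we have $\theta_t(L(\Gamma))\subset L(\Gamma)*\cS$. Moreover, for $a\in\bC\Gamma$,
\[
\Big\|\theta_t(a)-a-\sum_l\delta^l(a)\#X_t^{l,e}\Big\|_2=o(\sqrt t),
\]
where $\delta^l$ is the real derivation given by $\delta^l(u_g)=i\sum_hc^l(g,h)\,u_h\otimes u_{h^{-1}g}$.
\end{thm}

\begin{proof}
We have $dS_r(1_{l,h})=v_r(h)\,dX_r^{l,h}\,v_r(h)^*$. Using \eqref{eq:cocycle}, equation \eqref{eq:SDE} becomes
\begin{equation}\label{eq:mild}
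v_t(g)=e^{-\kappa(g)t/2}+i\sum_{l,h}c^l(g,h)\int_0^te^{-\kappa(g)(t-r)/2}\,v_r(h)\,dX_r^{l,h}\,\sigma_h(v_r(h^{-1}g)).
\end{equation}
The terms of the sum are orthogonal in $L^2$.

Let $E\colon B\to\widetilde B$ be the conditional expectation. It commutes with $\sigma$. The increments of the $X^{l,h}$ after time $r$ are free from $B_r$, so $E$ maps $B_r$ into the algebra generated by the $X^{l,h}$ up to time $r$. Put
\[
\psi_t(g)=\|v_t(g)-E(v_t(g))\|_2^2=1-\|E_\cL(\theta_t(u_g))\|_2^2.
\]
Let $e_\cL$ be the Jones projection of $\cL\subset B\rtimes\Gamma$. In the $L^2$-space of the basic construction,
\[
\psi_t(g)=\tfrac12\|\theta_t(u_g)e_\cL\theta_t(u_g)^*-e_\cL\|_{2,\Tr}^2.
\]
So $\psi_t$ is a bounded conditionally negative definite function.

Apply $E$ to the two factors on either side of $dX_r^{l,h}$ in \eqref{eq:mild}. The result is an element of $L^2(\widetilde B)$. For unitaries $a,b\in B$,
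\[
\|a\otimes b-E(a)\otimes E(b)\|_2^2\le\|a-E(a)\|_2^2+\|b-E(b)\|_2^2.
\]
The It\^o isometry therefore gives
\[
\psi_t(g)\le\int_0^t\sum_{l,h}c^l(g,h)^2\big(\psi_r(h)+\psi_r(h^{-1}g)\big)\,dr.
\]
Take $g=s\in\Sigma$, and use $\psi_r(h^{-1}s)\le2\psi_r(h)+2\psi_r(s)$ together with the Lipschitz condition. We get
\[
\max_{s\in\Sigma}\psi_t(s)\le C\int_0^t\max_{s\in\Sigma}\psi_r(s)\,dr.
\]
By Gronwall's lemma, $\psi_t$ vanishes on $\Sigma$. This proves the first assertion.

For each $h$ we have $v_r(h)\to1$ as $r\to0$. By \eqref{eq:mild}, the It\^o isometry and dominated convergence in $(l,h)$,
\[
\Big\|v_t(g)-1-i\sum_{l,h}c^l(g,h)X_t^{l,h}\Big\|_2^2=o(t).
\]
Since $X_t^{l,h}=u_hX_t^{l,e}u_h^*$, the second assertion follows.
\end{proof}

\section{Strong $1$-boundedness for graph products and groups}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:proofAB}

\begin{prop}\label{prop:gplower}
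Let $M$ be a graph product of Connes embeddable algebras. Then
\[
\sup_x\delta_0(x:M)\ge1-\beta^0+\beta_\cG,
\]
where $x$ runs over the finite self-adjoint tuples in $A$. If $x$ generates $A$, the inequality holds for $x$ itself.
\end{prop}

\begin{proof}
Let $\eta>0$. As $x$ grows, the kernels of the bounded $\cN$-linear maps $Z\ni\xi\mapsto\delta_\xi(x)$ decrease to $Z_0$. Choose $x$ so that the kernel has dimension less than $\dim Z_0+\eta$. Any $x$ generating $A$ will do. By Proposition \ref{prop:smooth}, there are smooth $\xi^1,\dots,\xi^m$ with $J\xi^l=-\xi^l$ that generate a closed submodule of codimension less than $\eta$ in $Z$. The matrix $\Xi=(\delta_{\xi^l}(x_i))_{i,l}$ has $J$-fixed entries, and \eqref{eq:dimZ} gives
\[
\rk\Xi\ge1-\beta^0+\beta_\cG-2\eta.
\]
Let $\alpha^l$ be the flow on $M*W^*(S_l)$ given by Theorem \ref{thm:flow}, extended so as to fix the other semicircular elements. By strong continuity, $\alpha_t=\alpha_t^1\circ\cdots\circ\alpha_t^m$ satisfies the hypothesis of Proposition \ref{prop:lower}. Hence $\delta_0(x:M)\ge\rk\Xi$.
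\end{proof}

\begin{lem}\label{lem:link}
Let $M$ be as above. If $M_{\mathrm{lk}(v)}$ has a minimal projection $e$, then $h(M)\ge\tau(e)^2h(M_v)$.
\end{lem}

\begin{proof}
Put $B=M_{\mathrm{lk}(v)}$, and let $zB\cong M_k(\bC)$ be the summand containing $e$. By \cite{CF}, $M=M_1*_B(B\ovt M_v)$, where $M_1$ is generated by the algebras at the other vertices. Inside $B\ovt M_v$ consider
\begin{align*}
F&=zB\oplus\bC(1-z),&Q&=(zB\ovt M_v)\oplus\bC(1-z),\\
B_1&=zB\oplus((1-z)B\ovt M_v),&B_2&=(zB\ovt M_v)\oplus(1-z)B.
\end{align*}
Then $B\ovt M_v=B_1*_BB_2$ and $B_2=B*_FQ$, because in both cases products of centered elements from different sides vanish. So $M=M_2*_FQ$ with $M_2=M_1*_BB_1$.

A microstate of size $m$ for $M_v$ gives one for $Q$ of size $n=\lceil m/\tau(e)\rceil$, by tensoring with $M_k(\bC)$ and adding a scalar block. The algebra $M_2$ has microstates of every large size, and we can arrange that they agree with the given representation of the finite dimensional algebra $F$. Conjugating them by a Haar unitary in the commutant of $F$ makes the two families asymptotically free over $F$ \cite[Section 3]{BDJ}. Thus, given $\cO$, every sufficiently good microstate of large size for $M_v$ gives an element of $\Omega_n(\cO)$.

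Let $y$ be a finite tuple in $M_v$. Suppose a unitary $U$ conjugates the value of one of these microstates on $(e,ey)$ to within $\eps$ of the value of another. Compress $U$ by the projection representing $e$ and take the polar decomposition. This gives an $m\times m$ unitary that conjugates the original values on $y$ to within $C\eps$ of each other, where $C$ depends only on $y$ and $\tau(e)$. Since $m/n\to\tau(e)$, the inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose $h(M)<\infty$. Proposition \ref{prop:gplower} and Lemma \ref{lem:orbit} give (1), and Lemma \ref{lem:link} gives (2).

Conversely, assume (1) and (2). If $M_{\mathrm{lk}(v)}$ is diffuse, then $M_v\subset M_v\ovt L^\infty[0,1]\subset M$, so $h(M_v:M)\le0$. Otherwise $h(M_v:M)\le h(M_v)<\infty$. Proposition \ref{prop:upper} now shows that $h(M)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
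Finite dimensional algebras have $h=0$, and here $\beta_\cG=\beta^1_{(2)}(A,\tau)$. So the equivalence follows from Theorem \ref{thm:A}. The formula follows from Proposition \ref{prop:gplower} and \eqref{eq:CS}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:C} and \ref{thm:D}}\label{sec:proofCD}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Proposition \ref{prop:lipschitz}, there are Lipschitz cocycles $c^l$, $l\in\Sigma$, for which the matrix $Y=(c^l(s))_{s,l}$ over $L^2(L(\Gamma))$ is as close as we wish to $P$. Rank is lower semicontinuous in $L^2$. So, given $\eta>0$, we may assume $\rk Y>\dim Z^1-\eta$.

For each $t>0$, identify $\cS$ with $W^*(S_1,S_2,\dots)$ in such a way that $t^{-1}X^{l,e}_{t^2}$ becomes $S_l$. By Theorem \ref{thm:SDE}, Proposition \ref{prop:lower} applies to $\alpha_t=\theta_{t^2}$ and $\Xi=(\delta^l(x_i))_{i,l}$. Hence $\delta_0(x:L(\Gamma))\ge\rk\Xi$.

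By the Leibniz rule, $(\delta^l(u_s))_{s,l}$ is a left multiple of $\Xi$. Moreover $\delta^l(u_s)=i(1\otimes u_s)\Delta(c^l(s))$, where $\Delta\colon L(\Gamma)\to L(\Gamma)\ovt L(\Gamma)^{\op}$ is the trace-preserving embedding with $\Delta(u_h)=u_h\otimes u_h^*$. So $\rk\Xi\ge\rk Y$. Letting $\eta\to0$ gives
\[
\delta_0(x)\ge\delta_0(x:L(\Gamma))\ge1-\beta^0_{(2)}(\Gamma)+\beta^1_{(2)}(\Gamma),
\]
and \eqref{eq:CS} gives equality. If $\beta^1_{(2)}(\Gamma)>0$, then $h(L(\Gamma))=\infty$ by Lemma \ref{lem:orbit}. If $\Gamma$ is sofic and $\beta^1_{(2)}(\Gamma)=0$, then $L(\Gamma)$ is strongly $1$-bounded by \cite{ShlSofic}; see also \cite[Theorem 1.1]{HJKvan}.
\end{proof}

Recall Popa's intertwining relation: $N\not\prec Q$ means that there is a net of unitaries $w_n\in N$ with $\|E_Q(yw_nz)\|_2\to0$ for all $y,z$ in the ambient algebra. We use the following case of \cite[Theorem A]{Vaes}. Let $N$ be an amenable subalgebra of a tracial amalgamated free product $M_1*_QM_2$. Then $N\prec Q$, or the algebra generated by the normalizer of $N$ intertwines into some $M_i$, or that algebra is amenable relative to $Q$.

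\begin{proof}[Proof of Theorem \ref{thm:D}]
Bounded cocycles are coboundaries, so they lie in a proper closed submodule of $Z^1$. By Proposition \ref{prop:lipschitz}, there is therefore an unbounded Lipschitz cocycle $c$. Apply Section \ref{sec:SDE} with $m=1$, and put $w_g=v_1(g)u_g\in\cL$. Choose $g_n$ with $\kappa(g_n)\to\infty$. We claim that
\begin{equation}\label{eq:mixing}
\|E_{L(\Gamma)}(yw_{g_n}z)\|_2\to0\quad\text{and}\quad\|E_\cS(yw_{g_n}z)\|_2\to0\qquad(y,z\in\cL).
\end{equation}
The second limit holds because $\cS\subset\widetilde B$, $w_g\in\widetilde Bu_g$ and $g_n\to\infty$.

For the first, let $a_k(t,g)\le1$ be the squared norm of the component of $v_t(g)$ in the $k$th Wigner chaos of $\widetilde B$. By \eqref{eq:mild}, $a_0(t,g)=e^{-\kappa(g)t}$, and for $k\ge1$
\[
a_k(t,g)=\sum_hc(g,h)^2\int_0^te^{-\kappa(g)(t-r)}\sum_{i+j=k-1}a_i(r,h)\,a_j(r,h^{-1}g)\,dr.
\]
The measure $c(g,h)^2e^{-\kappa(g)(t-r)}dr$ on $\Gamma\times[0,t]$ has mass at most $1$, and it has mass at most $e^{-\kappa(g)t/2}$ on $\{r\le t/2\}$. Also $\max(\kappa(h),\kappa(h^{-1}g))\ge\kappa(g)/4$. By induction on $k$, we get $a_k(t,g)\to0$ as $\kappa(g)\to\infty$, uniformly for $t$ bounded away from $0$. If $y,z$ are polynomials in the generators of $\widetilde B$, the elements $\sigma_g(z)y$ are uniformly bounded and lie in a fixed finite sum of chaoses. Hence
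\[
\|E_{L(\Gamma)}(yw_{g_n}z)\|_2=|\tau(v_1(g_n)\sigma_{g_n}(z)y)|\to0.
\]
By $L(\Gamma)$-bimodularity and density, \eqref{eq:mixing} follows.

Let $Q=A_0\rtimes\Gamma$, where $A_0$ is $\bC$ or $L^\infty(X)$, and let $N\subset Q$ be a Cartan subalgebra. Define a trace-preserving embedding
\[
\Theta\colon Q\to Q\ovt\cL=(Q\ovt L(\Gamma))*_Q(Q\ovt\cS),\qquad\Theta(au_g)=au_g\otimes w_g.
\]
The normalizer of $\Theta(N)$ generates an algebra containing $\Theta(Q)$. By \eqref{eq:mixing}, this algebra intertwines into neither side. It is not amenable relative to $Q\otimes1$ either. Indeed, $\ell^\infty(\Gamma)$ acts diagonally on $L^2(\cL)=\bigoplus_gL^2(\widetilde B)u_g$, and a $\Theta(Q)$-central state on $Q\ovt B(L^2(\cL))$ would restrict to an invariant mean on the nonamenable group $\Gamma$. Hence $\Theta(N)\prec Q\otimes1$.

If $N\not\prec A_0$, there are unitaries $b_n=\sum_gb_{n,g}u_g$ in $N$ with $\|b_{n,g}\|_2\to0$ for every $g$. The $w_g$ are orthonormal, so for $y,z\in\cL$ dominated convergence gives
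\[
\|E_{Q\otimes1}((1\otimes y)\Theta(b_n)(1\otimes z))\|_2^2=\sum_g\|b_{n,g}\|_2^2\,|\tau(yw_gz)|^2\to0.
\]
This contradicts $\Theta(N)\prec Q\otimes1$. Thus $N\prec A_0$. For $A_0=\bC$ this is impossible, since $N$ is diffuse. For $A_0=L^\infty(X)$ it implies that $N$ and $A_0$ are unitarily conjugate \cite[Theorem A.1]{Popa}.
\end{proof}

\subsection{General algebraically sofic algebras}

Finally we show that the conjecture of \cite{CdSHJKN} needs some restriction on the pair $(A,\tau)$. The only fact about algebraic soficity that we use is that tuples in $\bZ G$ are algebraically sofic when $G$ is sofic \cite[Section 3.2]{CdSHJKN}.

\begin{prop}\label{prop:counter}
There is a diffuse strongly $1$-bounded algebra $M$ with a weak$^*$-dense, finitely presented, algebraically sofic unital $*$-subalgebra $A$ such that $\beta^1_{(2)}(A,\tau)=1$.
\end{prop}

\begin{proof}
Let $G$ be the solvable group generated by the affine maps $a(t)=2t$ and $b(t)=2t+1$. These maps generate a free semigroup. The base $2$ logarithm of the slope grades $\bC G$, with $a$ and $b$ in degree $1$. Put $x=u_a+u_a^*$ and $y=u_b+u_b^*$. If a noncommutative polynomial $p$ has nonzero top homogeneous part $p_n$, then the degree $n$ component of $p(x,y)$ is $p_n(u_a,u_b)\ne0$. So the unital algebra $A$ generated by $x,y\in\bZ G$ is free on two generators. In particular it is finitely presented, and it is algebraically sofic.

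The algebra $M=W^*(x,y)\subset L(G)$ is hyperfinite. It is diffuse because $x$ has the arcsine law. So $M$ is strongly $1$-bounded \cite{JungS1B} and $\beta^0_{(2)}(A,\tau)=0$. The derivations of $A$ into $\cH$ form a module of dimension $2$, and therefore $\beta^1_{(2)}(A,\tau)=1$.
\end{proof}

\end{document}
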